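\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\cn}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\Ar}{\mathcal A}\newcommand{\Dr}{\mathcal D}
\newcommand{\Pp}{\mathcal P}\newcommand{\Qr}{\mathcal Q}
\newcommand{\Rr}{\mathcal R}\newcommand{\Tr}{\mathcal T}
\newcommand{\Xr}{\mathcal X}\newcommand{\Mr}{\mathcal M}
\newcommand{\ca}{\mathsf a}\newcommand{\cd}{\mathsf d}
\newcommand{\xR}{\mathbb R}\newcommand{\xT}{\mathbb T}
\newcommand{\xD}{\mathbb D}\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\gdd}{g^{\alpha\beta}\partial_{\alpha\beta}}

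\begin{document}
\title[Zero Mach number flames]{Zero Mach number flames, and the Darrieus--Landau limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zero Mach number combustion equations, with unit Lewis number, have solutions on a time interval independent of the flame thickness, and that these solutions converge to a solution of the Darrieus--Landau free boundary problem. The initial front is any periodic analytic graph in three dimensions. Neither its slope nor the thermal expansion is assumed small.
\end{abstract}
\maketitle

\section{Introduction}
A premixed gas with density $\rho$, velocity $u$, temperature $\theta$, dynamic pressure $\pi$ and fuel fraction $Y$, burning at zero Mach number, obeys the non-dimensional equations
\begin{equation}\label{full}
\left\{\begin{aligned}
&\partial_t\rho+\cn(\rho u)=0,\qquad \rho\theta=1,\\
&\rho D_tu+\nabla\pi=\delta\mu\Delta u,\\
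&\rho D_t\theta=\delta\Delta\theta+\delta^{-1}Q\rho YA(\theta),\\
&\rho D_tY=\delta\Delta Y-\delta^{-1}\rho YA(\theta),
\end{aligned}\right.
\end{equation}
where $D_t=\partial_t+u\cdot\nabla$, $\mu>0$ is the Prandtl number, $Q$ the heat release and $A$ the reaction rate (see \cite{Maj,MS}). The parameter $\delta\in(0,1]$ is the thickness of the flame. The Reynolds, P\'eclet and Damk\"ohler numbers are all of order $1/\delta$.

The hydrodynamic theory of flames rests on two successive limits. In the first, the Mach number tends to $0$ and the compressible equations reduce to a system such as \eqref{full}. Embid \cite{Embid} solved the reduced system. Alazard \cite{Al} proved the estimates which justify this limit for general gases. His estimates are uniform in the Reynolds and P\'eclet numbers, for reaction terms of size $O(1)$.

This paper deals with the second limit, $\delta\to0$, in which the reaction is stiff and the flame collapses onto a surface. One expects the model of Darrieus and Landau \cite{Dar,Lan}: two incompressible ideal fluids of different densities, separated by a front which converts one into the other at a constant rate. Formal derivations were given by Matalon and Matkowsky \cite{MM}, Pelc\'e and Clavin \cite{PC}, and Majda and Sethian \cite{MS}. To our knowledge, the limit had not been proved for curved fronts. Our main result proves it for analytic fronts.

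The closest rigorous results are of three kinds. Thin fronts and free interfaces have been much studied for reaction--diffusion models, in which the front does not act on a flow (see \cite{BBS,BL}). Sharp interface limits are known for Navier--Stokes/Allen--Cahn systems, where the velocity is divergence free and does not jump \cite{AFM,HL}. Finally, curved shocks and detonations have been treated under stability conditions \cite{GMWZ,CJLW}. The Darrieus--Landau model satisfies no such condition: wrinkles of frequency $j$ grow like $e^{cjt}$. In this respect the problem resembles that of Prandtl layers, which Sammartino and Caflisch \cite{SC} solved for analytic data. Here, however, the layer is free, the fluid crosses it, and it sheds vorticity of size $O(1)$ into the burnt gas.

\subsection{The equations}
We work in $\xD=\xT^2\times\xR$, with $x=(x',x_3)$ and $u=(u',u_3)$. The fresh gas is at rest at $x_3=-\infty$. The enthalpy $\theta+QY$ solves a homogeneous advection--diffusion equation, and we take it equal to a constant $\theta_+$. With $f(\theta)=(\theta_+-\theta)A(\theta)/\theta$, System \eqref{full} becomes
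\begin{equation}\label{ZM}
\left\{\begin{aligned}
&D_t\theta=\theta\cn u,\\
&\cn u=\delta\Delta\theta+\delta^{-1}f(\theta),\\
&D_tu+\theta\nabla\pi=\delta\mu\theta\Delta u.
\end{aligned}\right.
\end{equation}

Let $\theta_-$ be the temperature of the fresh gas. In the Darrieus--Landau model the flame is a surface $x_3=h(t,x')$, and
\begin{equation}\label{DL1}
D_tu+\theta_\pm\nabla\pi=0,\qquad \cn u=0\qquad\text{for }\pm(x_3-h)>0.
\end{equation}
On the front, with $N=(-\nabla_{x'}h,1)$ and $[\phi]=\phi_+-\phi_-$, one requires
\begin{equation}\label{DL2}
\partial_th=u_-\cdot N-m\theta_-|N|,\qquad [u]=m[\theta]\frac N{|N|},\qquad[\pi]=-m^2[\theta].
\end{equation}
The constant $m$ is the mass flux through a planar flame.

\subsection{Assumptions}
Fix $0<\theta_-<\theta_*<\theta_+$ and a real analytic function $h_0$ on $\xT^2$. We make the following assumptions.
\begin{enumerate}[(H1)]
\item The function $f$ is $C^\infty$, vanishes on $(0,\theta_*]$, is positive on $(\theta_*,\theta_+)$ and is analytic near $\theta_+$. Moreover $f(\theta_+)=0>f'(\theta_+)$.
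\item The function $X_0(x',y)$ is real and $C^\infty$, $X_0-y$ has compact support, $\partial_yX_0>0$ and $X_0(\cdot,0)=h_0$. It extends smoothly to a strip $|\operatorname{Im}x'|\le r_0$, holomorphically in $x'$. The function $y_0(x)$ defined by $x_3=X_0(x',y_0)$ satisfies
\[
|\nabla y_0|=1\ \text{ on }\{y_0=0\},\qquad |\nabla y_0|\ge3/4\ \text{ on }\{y_0\le0\}.
\]
\item The field $u_\star\in H^1(\xD)$ is divergence free. Its curl $\omega_0$ vanishes for $x_3<h_0$, and $e^{r_0|D_{x'}|}\bigl(\omega_0(x',X_0(x',y))\bigr)\in L^2(\xD)$.
\end{enumerate}

\begin{remark}
Assumption (H1) covers the Arrhenius law with an ignition cut-off. Assumption (H3) allows $u_\star=0$. Assumption (H2) only fixes a defining function of the front, and puts no restriction on $h_0$. To see this, let $\nu_0=(1+|\nabla h_0|^2)^{1/2}-1$. Take $\chi_0,\chi_1\in C_0^\infty(\xR)$ with $\chi_0=1$ near $0$, $\chi_1(0)=0$, $\chi_1'\le\chi_1'(0)=1$ and $\nu_0\chi_1'\ge-1/2$. Then $X_0=y+\chi_0(\eps y)h_0+\eps\chi_1(y/\eps)\nu_0$ satisfies (H2) for small $\eps$, with $|\nabla y_0|\ge1-O(\eps)$ everywhere.
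\end{remark}

Under (H1) it is classical (see \cite{BNS}) that there is a unique pair $(m,\Theta)$ such that
\begin{equation}\label{profile}
m\Theta'=\Theta''+f(\Theta),\qquad\Theta(\pm\infty)=\theta_\pm,\qquad\Theta(0)=\theta_*,
\end{equation}
and that $m>0$ and $\Theta'>0$. The function $b=\Theta''/\Theta'$ equals $m$ on $(-\infty,0]$. Since $\theta_+$ is a hyperbolic rest point, $b$ tends to a negative limit at $+\infty$, and all derivatives of $\Theta$ and $b$ decay exponentially.

Our initial data are
\begin{equation}\label{data}
\theta_0^\delta=\Theta(y_0/\delta),\qquad u_0^\delta=u_\star+\nabla\Psi^\delta,\qquad\Delta\Psi^\delta=\delta\Delta\theta_0^\delta+\delta^{-1}f(\theta_0^\delta),
\end{equation}
where $\nabla\Psi^\delta$ is bounded and vanishes at $x_3=-\infty$. They converge to $u_0=u_\star+\nabla\Psi$, where $\Delta\Psi$ is $m[\theta]$ times the area measure of the initial front.

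\subsection{Main result}
By a strong solution we mean one for which all the derivatives in \eqref{ZM} are locally square integrable.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)}. There are $T>0$ and $\delta_*>0$ such that, for all $\delta\in(0,\delta_*]$, the Cauchy problem \eqref{ZM}, \eqref{data} has a strong solution $(\theta^\delta,u^\delta)$ on $[0,T]$, bounded uniformly in $\delta$. Its ignition surface $\{\theta^\delta=\theta_*\}$ is a graph $x_3=h^\delta(t,x')$.

Moreover, there is a solution $(h,u,\pi)$ of \eqref{DL1}--\eqref{DL2} on $[0,T]$, with initial data $(h_0,u_0)$, such that, as $\delta\to0$:
\begin{enumerate}[\rm(i)]
\item $h^\delta\to h$ uniformly for $t\in[0,T]$ and $x'$ in a complex neighborhood of $\xT^2$;
\item $(\theta^\delta,u^\delta)\to(\theta_\pm,u)$ uniformly on compact subsets of $\{\pm(x_3-h)>0\}$.
\end{enumerate}
\end{theorem}

On each side, and up to the front, $\nabla u\in L^\infty_tL^2_x$ and $\nabla\pi\in L^2_{\rm loc}$. Thus \eqref{DL2} holds in the sense of traces. The existence of the limit solution is part of the conclusion. Two-dimensional flows are a special case. The theorem is local in time, and we do not treat other Lewis numbers or vorticity in the fresh gas.

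The proof uses no asymptotic expansion. The main point is to choose coordinates, depending on the solution, with two properties. Inside the flame, the coordinate surfaces are the isotherms. The stiff and non-analytic reaction term then becomes a known function, and the stability of the flame structure reduces to the coercivity of one scalar operator. Behind the flame, the coordinate surfaces move with the gas, up to a diffusive correction. Analyticity along these surfaces then propagates, although the vorticity is only $L^2$ across them.

The substitution $\theta=\Theta(y/\delta)$ comes from front propagation theory \cite{BBS}. The velocity $u-\delta\nabla\theta$ is used as in \cite{Al,DLi}. We also use the shrinking analytic weights of \cite{Chemin}, and monotone weights across the layer in the spirit of \cite{Goodman}.

The uniform estimates are proved in Section \ref{s:unif}, and the convergence in Section \ref{s:lim}. In Section \ref{s:inst} we deduce that \eqref{ZM} exhibits the Darrieus--Landau instability, which explains why we work with analytic fronts.

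\section{Preliminaries}
\subsection{The change of unknowns}
We use coordinates $(t,x',y)$ defined by $x_3=X(t,x',y)$, where $X$ is an unknown. From now on $\partial_t$, $\partial'=(\partial_1,\partial_2)$ and $\partial=(\partial',\partial_y)=(\partial_\alpha)_{1\le\alpha\le3}$ refer to these coordinates. The operators $D_t$, $\nabla$, $\cn$, $\curl$ and $\Delta$ keep their physical meaning. A bar denotes the mean over $\xT^2$ at fixed $y$. Set
\begin{gather*}
z=y/\delta,\qquad p=\partial'X,\qquad J=\partial_yX,\qquad N=(-p,1),\qquad n=N/|N|,\\
\ell=|\nabla y|=|N|/J,\qquad q=1/\ell-1,\qquad D_t'=\partial_t+u'\cdot\partial'.
\end{gather*}
If $g^{\alpha\beta}$ is the inverse metric, so that $g^{33}=\ell^2$, then
\begin{equation}\label{geo}
\begin{aligned}
\nabla&=(\partial',0)+J^{-1}N\partial_y,&J\cn u&=\partial'\cdot(Ju')+\partial_y(u\cdot N),\\
\Delta&=\gdd+(\Delta y)\partial_y,&J\Delta y&=-\gdd X,\\
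D_t&=D_t'+W\partial_y,&JW&=u\cdot N-\partial_tX.
\end{aligned}
\end{equation}

Fix $z_1>1$ such that, for $z\ge z_1-1$, we have $b(z)<0$, $f'(\Theta(z))<0$, and $f$ is analytic near $\Theta(z)$. Let $L\ge z_1+1$ be a large number, to be chosen. We use three smooth functions of $z$ with values in $[0,1]$, whose derivatives are bounded independently of $L$:
\begin{itemize}
\item $\chi=0$ for $|z|\le z_1$ and $\chi=1$ for $|z|\ge z_1+1$;
\item $\tilde\chi=0$ for $z\le z_1-1$ and $\tilde\chi=1$ for $z\ge z_1$;
\item $\zeta=1$ for $|z|\le L$ and $\zeta=0$ for $|z|\ge L+1$.
\end{itemize}
We seek the solution in the form
\begin{equation}\label{ansatz}
\theta=\Theta(z)+\chi(z)\sigma,\qquad u=v+\delta\nabla\theta .
\end{equation}
For small $\sigma$ we have $f(\theta)=f(\Theta)+\chi f_1\sigma$, where $f_1=\tilde\chi\int_0^1f'(\Theta+s\chi\sigma)\,ds$ is analytic in $\sigma$. Let $b_0=b$ for $z\le0$ and $b_0=\zeta b$ for $z\ge0$, and set
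\begin{equation}\label{KS}
\begin{aligned}
K_0&=m+2b_0(\ell-1)+\zeta b(\ell-1)^2,\\
S&=\Theta'\bigl(2(b-b_0)(\ell-1)+(1-\zeta)b(\ell-1)^2\bigr),\\
K&=\frac{\Theta'K_0+\ell^2\chi''\sigma+2\delta\chi'\nabla y\cdot\nabla\sigma}{\Theta'+\chi'\sigma}.
\end{aligned}
\end{equation}
Note that $S$ is supported in $|z|\ge L$, and that
\begin{equation}\label{flux}
(1+q)K_0=m+c\,q+\zeta b\,\ell q^2\qquad\text{with}\quad c(z)=m-2b_0(z).
\end{equation}

Introduce $E=\delta\Delta\theta+\delta^{-1}f(\theta)$, $\omega=\curl v$, $\Pp=D_t-\delta\theta\Delta$, and the brackets
\[
\{u,\phi\}_i=\sum_j(\nabla_iu_j\nabla_j\phi-\nabla_ju_j\nabla_i\phi),\qquad\{u,v\}=\sum_i\{u,v_i\}_i .
\]
The system that we solve for $(X,\sigma,v)$ is
\begin{equation}\label{sys}
\left\{\begin{aligned}
&W=\theta(K+\delta\Delta y),\\
&\Pp\sigma=\delta^{-1}\theta(f_1\sigma+S),\\
&D_tv+\theta\nabla\Pi=\mu\theta\bigl(\delta\Delta v-\nabla f(\theta)\bigr)+\delta\{u,\theta\},\\
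&{-\cn(\theta\nabla\Pi)}=\delta^{-1}(\theta f)'E+\{u,v\}+\delta\mu\nabla\theta\cdot\curl\omega-\delta\cn\{u,\theta\}.
\end{aligned}\right.
\end{equation}
Here $(\theta f)'=f(\theta)+\theta f'(\theta)$, and the initial data are $(X_0,0,u_0^\delta-\delta\nabla\theta_0^\delta)$. By \eqref{geo}, the first line is a parabolic equation for $X$, and it gives
\begin{equation}\label{P}
\Pp=D_t'+\theta K\partial_y-\delta\theta\gdd .
\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{l:alg}
Let $(X,\sigma,v)$ solve \eqref{sys} with these data and with the regularity of Lemma \ref{l:lwp} below. Then $\cn v=\delta^{-1}f(\theta)$, and $(\theta,u)$ solves \eqref{ZM} with $\pi=\Pi+\delta(\mu-1)E$. Moreover,
\begin{align}
&\begin{aligned}
\Pp\ell={}&\theta\ell\,\partial_yK-\ell\theta^{-1}\chi D_t'\sigma+n'\cdot\partial'(\theta K)\\
&+\ell\bigl(\partial'\cdot u'-n\cdot(n'\cdot\partial'u)\bigr)+\delta\bigl(\Delta y\,n'\cdot\partial'\theta-\theta\ell|\nabla n|^2\bigr),
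\end{aligned}\label{ell}\\
&D_t\omega+E\omega-\delta\mu\cn(\theta\nabla\omega)=\omega\cdot\nabla u-\nabla\theta\times\nabla(\Pi-\delta E)-\delta\mu\{\omega,\theta\}.\label{vort}
\end{align}
\end{lemma}

\begin{remark}\label{r:null}
The brackets, as well as $\nabla\theta\cdot\curl\omega$ and $\nabla\theta\times\nabla\phi$, are sums of $2\times2$ Jacobian determinants. In the new coordinates they therefore contain no product of two $y$-derivatives.
\end{remark}

\subsection{Nonlinear estimates}
Given $0\le\tau\le r\le1$, let $\Mr_s$ be the Fourier multiplier on $\xT^2$ with symbol $e^{\tau(1+|\xi|)}(1+r|\xi|)^{2+s}$. Let $\Ar^s$ be the space with norm $|\phi|_s=\|\Mr_s\phi\|_{L^2}$. For $s\ge-1/2$ it is an algebra, and
\begin{equation}\label{tame}
|\phi_1\phi_2|_{1/2}\le C|\phi_1|_0|\phi_2|_{1/2}+C|\phi_1|_{1/2}|\phi_2|_0 .
\end{equation}
The constants depend on $r$ but not on $\tau$.

\smallbreak\noindent\textbf{Notation.}
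We write $\|\cdot\|_s$ for the norm of $L^2(\xR_y;\Ar^s)$. For $s=0$ we write $\|\cdot\|$, and $\langle\cdot,\cdot\rangle$ is the scalar product. The norms of $L^\infty(\xR_y;\Ar^0)$ and $L^1(\xR_y;\Ar^0)$ are $\|\cdot\|_\infty$ and $\|\cdot\|_{L^1}$.
\smallbreak

We have $|\langle\phi_1,\phi_2\rangle|\le\|\phi_1\|_{-1/2}\|\phi_2\|_{1/2}$. Integration in $y$ gives the trace estimates
\begin{equation}\label{trace}
\|\phi\|_\infty^2\le2\|\phi\|\,\|\partial_y\phi\|,\qquad\sup_y|\partial'\phi|_{s-1/2}\le C\|\partial\phi\|_s .
\end{equation}

Set
\[
\Sigma=(\sigma,\delta\partial\sigma),\qquad Z=(p,q,\Sigma),\qquad Z_0=Z|_{t=0}=(p_0,q_0,0).
\]

\begin{definition}
A \emph{coefficient} is a function $\ca(z,Z)$ which is smooth in $z$, real for real $Z$, and holomorphic for $Z$ in a fixed convex neighborhood of the range of $Z_0$. It must be bounded, and its $z$-derivatives must be $O(e^{-\gamma_0|z|})$, for a fixed small $\gamma_0>0$. We write $\cd$ for a coefficient which is itself $O(e^{-\gamma_0|z|})$. Both symbols are generic, and sums over components are understood.
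\end{definition}

For instance $J$, $n$, $\ell$, $g^{\alpha\beta}$, $\theta$, $\delta\nabla\theta$, $f(\theta)$, $f_1$ and $K$ are coefficients. We have
\[
\partial^2X=\ca\,\partial(p,q),\qquad\partial'\ca=\ca\,\partial'Z,\qquad\partial_y\ca=\delta^{-1}\cd+\ca\,\partial_yZ.
\]
Only finitely many coefficients occur below. Their suprema, and those of their derivatives, are bounded independently of $L$. The constants in the decay bounds may depend on $L$.

\begin{lemma}\label{l:coef}
Let $\eps>0$. If $r$ is small enough, and then $\eta>0$ is small enough, the following holds whenever $\|Z-Z_0\|_\infty\le2\eta$. For each $y$ and $s\in\{0,1/2\}$,
\begin{gather*}
|\ca(z,Z)|_s\le C(1+|Z-Z_0|_s)\sup|\ca(z,\cdot)|,\\
\bigl\|\Mr_s\bigl(\ca(z,Z)\phi\bigr)-\ca(z,Z_0)\Mr_s\phi\bigr\|_{L^2(\xT^2)}\le\eps|\phi|_s+sC|Z-Z_0|_{1/2}|\phi|_0 .
\end{gather*}
\end{lemma}
\begin{proof}
Expand $\ca(z,Z)$ in powers of $Z-Z_0$. The Taylor coefficients are holomorphic in a fixed strip in $x'$ and obey Cauchy's bounds there. The algebra property and \eqref{tame} give the first estimate, and also $|\ca(z,Z)-\ca(z,Z_0)|_s\le C|Z-Z_0|_s$.

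It remains to commute $\Mr_s$ with $a=\ca(z,Z_0)$. The function $M(\xi)=e^{\tau|\xi|}(1+r|\xi|)^{2+s}$ is even and submultiplicative, so $|M(\xi)/M(\xi')-1|\le M(\xi-\xi')-1$. Hence the norm of $\Mr_sa\Mr_s^{-1}-a$ on $L^2$ is at most $\sum_\xi(M(\xi)-1)|\hat a(\xi)|=O(r)$.
\end{proof}

\subsection{An elliptic lemma}
Let $(B,\vartheta)$ be either $(Jg,1)$ or $(J\theta g,\Theta)$. Then $\partial_\alpha(B^{\alpha\beta}\partial_\beta\,\cdot)$ is $J\Delta$ or $J\cn(\theta\nabla\cdot)$, respectively. Consider the problem
\begin{equation}\label{ellip}
\partial_\alpha(B^{\alpha\beta}\partial_\beta P-H^\alpha)=G,\qquad\overline{B^{3\beta}\partial_\beta P-H^3}=\int_{-\infty}^y\overline G .
\end{equation}

\begin{lemma}\label{l:ell}
Let $r$ and $\eta$ be small, $\|Z-Z_0\|_\infty\le2\eta$, $s\in\{0,1/2\}$ and $G=G_1+G_2$. Then \eqref{ellip} has a solution $P=P_0(y)+P_1$ with
\[
\|\partial_yP_0\|_\infty+\|\partial P_1\|_s\le C\bigl(\|H\|_s+\|G_1\|_{L^1}+\|G_2\|_{-1/2}+\|\overline{G_2}\|_{L^1}\bigr),
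\]
where $C$ depends on $\|Z\|+\|\partial Z\|$ but not on $\delta$. Up to a constant, it is the only solution with $\partial_yP_0\in L^\infty$ and $\partial P_1\in L^2$. The same holds if $G_1$ is a finite measure in $y$, or if $\theta$ and $\Theta$ are replaced by the step function $\theta_\pm$.
\end{lemma}
\begin{proof}
Let $\mathcal G=\int_{-\infty}^y\overline G$ and $\partial_yP_0=\mathcal G/\vartheta$. Since $B/\vartheta-I=\ca Z$, the function $P_1$ must solve the same problem with $H$ replaced by $H+\ca Z\mathcal G$ and $G$ by $G-\overline G$. By \eqref{trace}, the pairing of $G-\overline G$ with $\phi$ in $L^2(\xR;\Ar^s)$ is at most $C(\|G_1\|_{L^1}+\|G_2\|_{-1/2})\|\partial\phi\|_s$.

For $s=0$, the form $\langle B\partial\phi,\partial\phi\rangle$ is coercive by Lemma \ref{l:coef}, and the Lax--Milgram theorem gives $P_1$. For $s=1/2$, the same argument applies after adding a large multiple of $\langle\cdot,\cdot\rangle$ to the scalar product of $L^2(\xR;\Ar^{1/2})$. The mean flux for $P_1$ is constant and square integrable, hence zero.

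Finally, if $H=0$ and $G=0$, the second condition in \eqref{ellip} shows that $\partial_yP_0\in L^2$. Then $\partial P\in L^2$, and $P$ is constant.
\end{proof}

\section{Uniform estimates}\label{s:unif}
\subsection*{Step 1: a refined statement}
Let $0<2\gamma\le\gamma_0$, and introduce the weights
\[
\kappa=e^{\gamma\langle z\rangle},\qquad\kappa_-=(1+e^{-2\gamma z})^{1/2},\qquad\text{where }\langle z\rangle=(1+z^2)^{1/2}.
\]
The quantity to be estimated is $V=(V_1,\dots,V_4)$, with
\[
V_1=\kappa\,(\Sigma/\delta,\partial\Sigma),\qquad V_2=\kappa^{-1}q/\delta,\qquad V_3=\partial(p,q),\qquad V_4=\kappa_-\omega .
\]
The corresponding dissipations are
\begin{gather*}
\Dr_j=\delta^{1/2}\|\partial V_j\|+\delta^{-1/2}\|V_j\|\quad(j=1,2),\\
\Dr_3=\delta^{1/2}\|\partial V_3\|,\qquad\Dr_4=\delta^{1/2}\|\partial V_4\|+\delta^{-1/2}\|e^{-\gamma z}\omega\|.
\end{gather*}
We remove the jump of the velocity by setting
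\begin{equation}\label{w}
w=v-F(z)\nabla y,\qquad F(z)=\int_{-\infty}^zf(\Theta)=m(\Theta-\theta_-)-\Theta' .
\end{equation}
Norms at time $t$ are taken with $\tau=r-\lambda t$, where $\lambda\ge1$ and $t\le T=r/(2\lambda)$. On an interval $[0,t_*]\subset[0,T]$, define
\begin{align*}
\Omega_j&=\sup_{[0,t_*]}\|V_j\|^2+\int_0^{t_*}\bigl(\lambda\|V_j\|_{1/2}^2+\Dr_j^2\bigr)dt,\qquad\Omega=\Omega_1+\dots+\Omega_4,\\
\Omega_0&=\sup_{[0,t_*]}\bigl(\|Z-Z_0\|+\|Z-Z_0\|_\infty+\|w'-w'(0)\|\bigr).
\end{align*}

\begin{theorem}\label{t:unif}
One can choose, in this order, $\gamma$, $r$, $\eta$, $L$, $M$, $\lambda$ and $\delta_*$ so that, for all $\delta\le\delta_*$, System \eqref{sys} has a solution on $[0,T]$ with $\Omega\le M$ and $\Omega_0\le\eta$.
\end{theorem}

\subsection*{Step 2: local well posedness}
We first check the data. By \eqref{w},
\begin{equation}\label{divw}
\begin{gathered}
\Delta w=\nabla\cn w-\curl\omega,\\
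\cn w=\delta^{-1}\bigl(f(\theta)-\ell^2f(\Theta)\bigr)-F\Delta y=\ca\,\sigma/\delta+\cd\,q/\delta+\ca\,\partial(p,q).
\end{gathered}
\end{equation}
Since $q_0=O(|y|)$ and $\sigma(0)=0$, we have
\begin{equation}\label{init}
V_1(0)=0,\qquad\|V_2(0)\|^2\le C\delta,\qquad\|V(0)\|\le C.
\end{equation}
Lemma \ref{l:ell} then gives $\|\partial w(0)\|\le C$. The field $w(0)-u_\star$ is a gradient, so its horizontal components have zero mean on horizontal planes. Poincar\'e's inequality yields $\|w'(0)\|\le C$. All these constants are independent of $\delta$.

Now fix $\delta$ and $\tau$. Let $\mathbf H^j$ be the space of $\phi$ with $\|\partial^i\phi\|<\infty$ for $i\le j$. Let $\iota(y)$ be a smooth step from $0$ to $1$. For $j=0,1,2$, set
\[
\Xr_j=(\mathbf H^{j+1}\oplus\xR\oplus\xR\iota)\times\mathbf H^{j+1}\times(\mathbf H^j\oplus\xR\iota e_3).
\]
The unknown is $\mathbf U=(X-y,\kappa\sigma,v)$. It belongs to $\Xr_1$ initially; for the mean of $v_3$ this follows from the identity
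\begin{equation}\label{mean}
\overline{v\cdot N}=\delta^{-1}\int_{-\infty}^y\overline{Jf(\theta)} .
\end{equation}

\begin{lemma}\label{l:lwp}
For data in $\Xr_1$ with $\|Z-Z_0\|_\infty<2\eta$, System \eqref{sys} has a unique local solution $\mathbf U\in L^2_t\Xr_2\cap H^1_t\Xr_0\subset C^0_t\Xr_1$. If initially $\cn v=\delta^{-1}f(\theta)$ and $V_4\in\mathbf H^0$, then $V_4\in C^0_t\mathbf H^0\cap L^2_t\mathbf H^1$.
\end{lemma}
\begin{proof}
We have $\{u,v\}=\cn(u\cdot\nabla v-u\cn v)$ and $\nabla\theta\cdot\curl\omega=\cn(\omega\times\nabla\theta)$. So the last equation of \eqref{sys} has the form \eqref{ellip}, with $G=-\delta^{-1}J(\theta f)'E$, and we define $\Pi$ by Lemma \ref{l:ell}. Both $H$ and $\kappa G$ are locally Lipschitz functions of $\mathbf U\in\Xr_1$ with values in $\mathbf H^0$. Hence so is $\theta\nabla\Pi$, with values in $\mathbf H^0\oplus\xR\iota e_3$.

Since $\mathbf H^1$ is an algebra, \eqref{sys} takes the form
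\[
\partial_t\mathbf U-\delta\operatorname{diag}(1,1,\mu)\,\theta\gdd\mathbf U=\mathcal F(\mathbf U)+\bigl(0,0,\delta(\mu-1)\theta\Delta y\,\partial_yv\bigr),
\]
with $\mathcal F\colon\Xr_1\to\Xr_0$ locally Lipschitz. The last term is of lower order, since by \eqref{trace} it is bounded by $C\|\partial^2X\|\,\|\partial v\|^{1/2}\|\partial^2v\|^{1/2}$.

Freeze $\theta g$ at the initial time. Lemma \ref{l:coef} gives G\aa rding's inequality. Energy estimates for the first and second derivatives, and a homotopy to the heat operator, then show that the linear problem has maximal $L^2$ regularity from $\Xr_0$ to $\Xr_2$. The components along $1$ and $\iota$ obey ordinary differential equations. The usual contraction argument now applies (see \cite[Chapter 5]{PS}).

For the last assertion, view \eqref{vort} as a linear parabolic equation for $\omega$. Its lower order coefficients lie in $L^\infty_t(L^2+L^\infty)(\xR;\Ar^0)$. Its source $\nabla\theta\times\nabla(\Pi-\delta E)$ lies in $\kappa^{-1}L^2_t\mathbf H^0$. The energy estimate with weight $\min(\kappa_-,j)$ is therefore uniform in $j$, and we let $j\to\infty$.
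\end{proof}

Theorem \ref{t:unif} reduces to the following estimate.

\begin{proposition}\label{p:apriori}
One can choose $\gamma$, $r$, $\eta$, $L$ and $C_0$ so that the following holds. For each $M$ there is $C_M$, independent of $\delta$, $\lambda$ and $t_*$, such that $\Omega\le M$ and $\Omega_0\le\eta$ imply
\[
\Omega\le C_0+C_M(\lambda^{-1}+\delta),\qquad\Omega_0\le C_M\lambda^{-1/4}.
\]
\end{proposition}

Indeed, we may assume $\|V(0)\|^2\le C_0$. Take $M=2C_0+2$, then $\lambda$ large and $\delta_*$ small. The assumed bounds then improve to $\Omega\le M/2$ and $\Omega_0\le\eta/2$. Suppose they hold on $[0,t_*)$, and freeze $\tau=r-\lambda t_*$. Together with \eqref{divw}, \eqref{mean} and the parabolic estimate for $v$, they bound $\mathbf U$ in $L^2_t\Xr_2\cap H^1_t\Xr_0$. So $\mathbf U$ has a limit in $\Xr_1$ at $t_*$. Lemma \ref{l:lwp} continues the solution past $t_*$, with $\Omega\le M$ and $\Omega_0\le\eta$ by continuity.

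\begin{nota}
Until the end of this section we assume $\Omega\le M$ and $\Omega_0\le\eta$. Constants $C$ depend only on the data, $\gamma$ and $r$, and from Step 5 onward also on $L$. Constants $C_M$ may depend on $L$ and $M$ as well. We denote by $\Rr$ any nonnegative function of time such that
\[
\int_0^{t_*}\Rr^2\,dt\le C_M(\lambda^{-1}+\delta).
\]
We write $O(V)$ for a sum of components of $V$ multiplied by functions with $\|\cdot\|_\infty\le C_M$. A \emph{tangential term} $\Tr$ is a sum of terms $\ca\,\partial'(Z,w)$. A \emph{quadratic term} $\Qr$ is a sum of terms $\delta\,O(V)\,O(V,\partial w)$.
\end{nota}

\subsection*{Step 3: energy estimates for scalar equations}
We first record the size of the error terms. From $\Omega\le M$, $t_*\le1/\lambda$ and \eqref{trace},
\begin{equation}\label{R}
1+\|V\|_{1/2}+\delta\|\partial V\|+\delta^{1/2}\|V\|_\infty\le\Rr,\qquad\|\kappa\Sigma\|_\infty\le C_M\delta^{1/2}.
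\end{equation}
Also $\sup_y|Z|_{1/2}\le C_M$, so coefficients are bounded multipliers on $\Ar^s$ for $|s|\le1/2$. Lemma \ref{l:ell} applied to \eqref{divw} gives $\|\partial w\|_s\le C_M\|V\|_s$ for $s=0,1/2$. Since $\|w'\|\le C$, it follows that $\|u'\|_\infty\le C_M$. Using \eqref{trace} and $\|\kappa^{-1}\|_{L^2(\xR_y)}=C\delta^{1/2}$, we get
\begin{equation}\label{T}
\begin{gathered}
\|\Tr\|\le C_M,\\
\|\Tr\|_{1/2}+\|\Tr\|_\infty+\delta^{-1/2}\|\kappa^{-1}\Tr\|+\delta^{-1/2}\|\Qr\|\le\Rr .
\end{gathered}
\end{equation}
The fields $u-w$ and $v-w$ are coefficients, and $\partial_yp=\partial'J$. Therefore
\begin{equation}\label{struct}
\begin{gathered}
\partial'(u,v)=\Tr,\qquad\partial(u,v)=\delta^{-1}\cd+\ca\,\partial(Z,w),\qquad\partial p=\Tr,\\
\delta\partial'\theta=\ca\Sigma,\qquad\delta\partial\theta=\cd+\ca\Sigma .
\end{gathered}
\end{equation}

The first lemma concerns the equation
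\begin{equation}\label{model}
\varrho D_t'\phi+\bigl(a_1+a_2(\ell-1)\one_{y<0}\bigr)\partial_y\phi+\delta^{-1}a_0\phi-\delta\partial_\alpha(B^{\alpha\beta}\partial_\beta\phi)=G.
\end{equation}
Here $\varrho$, $a_0$ and $a_1$ are bounded functions of $z$, $a_2\ge0$ is a constant, and $B$ is a matrix of coefficients. We assume that $\varrho$ and $B(z,Z_0)$ are uniformly positive.

\begin{lemma}\label{l:L2}
Let $k(z)>0$ satisfy $k'=\gamma\mathsf sk$, with $|\mathsf s|\le\varpi\le1$ for some function $\varpi(z)$. Assume that $\varpi\ge1/2$ and $a_2\mathsf s\le0$ for $z<0$, and that
\begin{equation}\label{coer}
a_0-\tfrac12a_1'-\gamma\mathsf sa_1-\tfrac14\gamma a_2|\mathsf s|\one_{z<0}\ge c_0\gamma\varpi ,\qquad c_0>0.
\end{equation}
Let $\gamma$ be small in terms of $c_0$ and $B(z,Z_0)$, and then let $r$ and $\eta$ be small. Then
\begin{multline*}
\frac d{dt}\|\varrho^{1/2}k\phi\|^2+\frac1C\Bigl(\lambda\|k\phi\|_{1/2}^2+\delta\|k\partial\phi\|^2+\delta^{-1}\|\varpi^{1/2}k\phi\|^2\Bigr)\\
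\le2\langle G,k^2\phi\rangle+C_M\|k\phi\|_{1/2}^2 .
\end{multline*}
\end{lemma}
\begin{proof}
Take the scalar product with $k^2\phi$. The decrease of $\tau$ produces the term in $\lambda$. The term $u'\cdot\partial'\phi$ contributes at most $C_M\|k\phi\|_{1/2}^2$. By Lemma \ref{l:coef}, we may commute $\Mr_0$ with $B$ and $\ell$ and evaluate them at $Z_0$. The error is at most a fixed multiple of
\[
\eps\bigl(\delta\|k\partial\phi\|^2+\|k\partial\phi\|\,\|\varpi k\phi\|\bigr).
\]
Now integrate the drift by parts. There is no boundary term, since $\ell_0=1$ at $y=0$. For $y<0$ we have $\ell_0-1\ge-1/4$, and $\partial_y\ell_0$ is bounded. So by \eqref{coer}, the drift and $a_0$ contribute at least $c_0\gamma\delta^{-1}\|\varpi^{1/2}k\phi\|^2-C\|k\phi\|^2$. The diffusion contributes at least $c_1\delta\|k\partial\phi\|^2-C_1\gamma^2\delta^{-1}\|\varpi k\phi\|^2$, where $c_1$ and $C_1$ depend only on $B(z,Z_0)$. It remains to take $\gamma$ small, and then $\eps$ small.
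\end{proof}

We use Lemma \ref{l:L2} three times, with constants independent of $L$. Together with Lemmas \ref{l:ell} and \ref{l:lwp} and the next lemma, this fixes $\gamma$, $r$ and $\eta$.

\begin{lemma}\label{l:H1}
Suppose that $D_t'\phi+a_1(z)\partial_y\phi-\delta\theta\gdd\phi=G+\Tr$, in one of the following cases:
\begin{enumerate}[\rm(a)]
\item $\phi=\Sigma$, $a_1=0$, $\Tr=0$, and $k=k_1=\kappa$;
\item $\phi\in\{p,q\}$, $a_1$ is a coefficient, $k=1$ and $k_1=\kappa^{-1}$.
\end{enumerate}
Then
\begin{multline*}
\frac d{dt}\|k\partial\phi\|^2+\lambda\|k\partial\phi\|_{1/2}^2+\frac\delta C\|k\partial^2\phi\|^2\\
\le\frac C\delta\bigl(\|k_1\partial\phi\|^2+\|kG\|^2\bigr)+\Rr^2 ,
\end{multline*}
where $C$ may depend on $L$ in case {\rm(b)} only.
\end{lemma}
\begin{proof}
Let $B=\theta g$. Each first derivative $\phi_1$ of $\phi$ solves an equation of the form
\begin{multline*}
D_t'\phi_1+a_1\partial_y\phi_1-\delta\partial_\alpha(B^{\alpha\beta}\partial_\beta\phi_1)=\partial G+\partial\Tr\\
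+\delta^{-1}\cd\,\partial\phi+\ca\,\partial(Z,w)\,\partial'\phi+\bigl(\cd+\delta O(V)\bigr)\partial^2\phi .
\end{multline*}
Take the scalar product with $k^2\phi_1$, and set $x_1=\delta^{-1/2}\|k_1\partial\phi\|$ and $x_2=\delta^{1/2}\|k\partial^2\phi\|$. The left side gives the stated terms, up to $Cx_1(x_1+x_2)+\Rr^2$. After an integration by parts, $\partial G$ contributes at most $C\delta^{-1/2}\|kG\|(x_1+x_2)$.

By \eqref{trace}, $\|k\partial'\phi\|_\infty\le\Rr$. So the last three terms contribute at most $Cx_1^2$, $\Rr^2$ and $(Cx_1+\Rr)x_2$, respectively. Finally,
\[
\partial\Tr=\ca\,\partial'\partial(Z,w)+\Tr\,\partial Z+\delta^{-1}\cd\,\Tr .
\]
The first two terms have $\|\cdot\|_{-1/2}\le\Rr$ and contribute $\Rr^2$. By \eqref{T}, the third contributes $\Rr x_1$. Young's inequality concludes the proof.
\end{proof}

\subsection*{Step 4: the structure of the flame}
We show that $V_1$ and $V_2$ are small. They are coupled at order $1/\delta$, but $q$ acts on $\sigma$ only through the tail of the profile.

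\begin{proposition}\label{p:flame}
If $L$ is large enough, then $\Omega_1+\Omega_2\le C_M(\lambda^{-1}+\delta)$.
\end{proposition}
\begin{proof}
Let $\eps_L=\sup_{|z|\ge L}\kappa^2\Theta'$, which tends to $0$ as $L\to\infty$. By \eqref{KS}, $S$ is $q$ times a coefficient which, together with its derivatives, is $O(\eps_L\kappa^{-2})$. Hence
\begin{equation}\label{Sest}
\delta^{-1/2}\bigl\|\kappa\bigl(S/\delta,\partial(\theta S)\bigr)\bigr\|\le C\eps_L\Dr_2+\Rr .
\end{equation}
Set $\tilde g=\theta g/\Theta$. Directly from the definitions,
\begin{equation}\label{drift}
\partial\tilde g=O(V),\qquad\theta K/\Theta=m+2m(\ell-1)\one_{y<0}+\delta O(V).
\end{equation}

\smallskip\noindent\emph{Estimate for $\sigma$.}
Divide the second equation of \eqref{sys} by $\delta\Theta$. By \eqref{P} and \eqref{drift}, $\phi=\sigma/\delta$ solves \eqref{model} with
\begin{gather*}
\varrho=1/\Theta,\quad a_0=-\tilde\chi f'(\Theta),\quad a_1=m,\quad a_2=2m,\quad B=\tilde g,\\
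G=\delta^{-2}\theta S/\Theta+\delta^{-1}\kappa^{-1}\Qr .
\end{gather*}
Take $\varpi=1$, $\mathsf s=-1$ for $z\le z_1$ and $\mathsf s=1$ for $z\ge z_1+1$, so that $k$ is comparable to $\kappa$. Condition \eqref{coer} holds because $a_0\ge0$ everywhere and $a_0$ has a positive lower bound for $z\ge z_1$. Lemma \ref{l:L2}, \eqref{T} and \eqref{Sest} give
\begin{equation}\label{s0}
\sup\|\kappa\sigma/\delta\|^2+\int\Bigl(\lambda\|\kappa\sigma/\delta\|_{1/2}^2+\delta^{-1}\|\kappa\Sigma/\delta\|^2\Bigr)\le C\eps_L^2\Omega_2+\int\Rr^2 .
\end{equation}

Next, write the same equation as $(D_t'-\delta\theta\gdd)\sigma=\delta^{-1}(\ca\Sigma+\theta S)$ and apply $\delta\partial$. By \eqref{struct},
\begin{equation}\label{Sig}
(D_t'-\delta\theta\gdd)\Sigma=\ca\,(\Sigma/\delta,\partial\Sigma)+\bigl(\theta S/\delta,\partial(\theta S)\bigr)+\kappa^{-1}\Qr .
\end{equation}
So Lemma \ref{l:H1}(a) applies, with right side $C\delta^{-1}\|V_1\|^2+C\eps_L^2\Dr_2^2+\Rr^2$. For every $\eps>0$, interpolation gives $\|V_1\|\le\eps\delta\|\kappa\partial^2\Sigma\|+C_\eps\|\kappa\Sigma/\delta\|$. Combining this with \eqref{s0}, we obtain
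\begin{equation}\label{O1}
\Omega_1\le C\eps_L^2\Omega_2+\int\Rr^2 .
\end{equation}

\smallskip\noindent\emph{Estimate for $q$.}
We have $\Pp q=-\ell^{-2}\Pp\ell+\Qr$. So \eqref{ell} and \eqref{P} give
\[
D_t'q+\theta\partial_y\bigl((1+q)K\bigr)-\delta\theta\gdd q=\Tr+\Qr+\ca D_t'\sigma .
\]
Insert \eqref{flux}, the relation $K-K_0=\ca\Sigma$, and the equation for $\sigma$. The terms $\sigma\partial_y(cq)$, $\partial_y(\zeta b\ell q^2)$ and $\Sigma\,\partial Z$ are of type $\Qr$. We find
\begin{equation}\label{q}
\begin{gathered}
D_t'q+\Theta\,\partial_y(cq)-\delta\theta\gdd q=\Tr+G_q,\\
\delta^{-1/2}\|G_q\|\le C(\Dr_1+\eps_L\Dr_2)+\Rr .
\end{gathered}
\end{equation}

The speed $c$ equals $-m$ for $z\le0$, does not depend on $L$ for $z\le z_1$, and satisfies $m\le c\le C$ for $z\ge z_1$. Thus perturbations leave the flame on both sides. Since $c$ need not be monotone, we factor out a positive supersolution. Let $\mathcal I(z)=\int_0^zc$. Let $\Phi=\tanh z-\beta_L$, where $\beta_L$ is chosen so that $\int_\xR e^{-\mathcal I}\Phi=0$. Then $\beta_L$ stays in a compact subset of $(-1,1)$. Define
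\[
\psi(z)=e^{\mathcal I(z)}\int_z^\infty e^{-\mathcal I}\Phi=-e^{\mathcal I(z)}\int_{-\infty}^ze^{-\mathcal I}\Phi,\qquad\text{so that}\quad c\psi-\psi'=\Phi .
\]
Use the first formula where $\Phi\ge0$ and the second where $\Phi\le0$. This shows that $\psi>0$, and that $\psi$, $1/\psi$ and $\psi'$ are bounded independently of $L$. The derivatives of $\psi$ are $O(e^{-2|z|})$, since $c$ is constant near $\pm\infty$.

Put $q=\psi\hat q$. By \eqref{drift},
\begin{multline*}
\partial_y(cq)-\delta\tilde g^{\alpha\beta}\partial_{\alpha\beta}q=\partial_y(\Phi\hat q)-\delta\partial_\alpha(\psi\tilde g^{\alpha\beta}\partial_\beta\hat q)\\
-\sum_{i=1,2}\partial_i(\tilde g^{i3}\psi'\hat q)-\partial_y\bigl((\tilde g^{33}-1)\psi'\hat q\bigr)+\Qr .
\end{multline*}
The sum over $i$ is of type $\Tr$. The term after it is of type $\Qr$, because $\tilde g^{33}-1=\ca\,(q,\sigma)$. Hence $\phi=\hat q/\delta$ solves \eqref{model} with
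\begin{gather*}
\varrho=\psi/\Theta,\quad a_0=\Phi',\quad a_1=\Phi,\quad a_2=0,\quad B=\psi\tilde g,\\
G=\delta^{-1}(\Tr+\Qr+G_q/\Theta).
\end{gather*}
Take $k=\kappa^{-1}$ and $\varpi=1$. The left side of \eqref{coer} is $\Phi'/2+\gamma\Phi z/\langle z\rangle$. It is at least $c_0\gamma$ for small $\gamma$, since $\Phi'>0$ and $\Phi z/\langle z\rangle$ has positive limits at $\pm\infty$. Moreover $|\langle G,k^2\phi\rangle|\le C\delta^{1/2}\|\kappa^{-1}G\|\,\Dr_2$. Lemma \ref{l:L2}, \eqref{init} and \eqref{T} give
\[
\Omega_2\le C\bigl(\delta+\Omega_1+\eps_L^2\Omega_2\bigr)+\int\Rr^2 .
\]
Here and in \eqref{O1}, $C$ is independent of $L$. The result follows for large $L$.
\end{proof}

From now on $L$ is fixed, and $\Dr_1+\Dr_2\le\Rr$. Since $\partial p=\Tr$, we also have
\begin{equation}\label{loc}
\delta^{-1/2}\|\kappa^{-1}(q/\delta,\partial Z)\|\le\Rr .
\end{equation}

\subsection*{Step 5: estimates for the coordinates}
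The first equation of \eqref{sys} reads $D_t'X+\theta KJ-\delta\theta\gdd X=u_3$. Differentiating in $x_i$, for $i=1,2$, gives
\begin{equation}\label{p}
\begin{aligned}
(D_t'-\delta\theta\gdd)p_i&=N\cdot\partial_iu-\partial_i(\theta KJ)+\delta\,\partial_i(\theta g^{\alpha\beta})\partial_{\alpha\beta}X\\
&=\Tr+\Qr .
\end{aligned}
\end{equation}
Apply Lemma \ref{l:H1}(b) to \eqref{p}. Apply it also to \eqref{q}, with $a_1=\Theta c$ and $G=G_q-\delta^{-1}\Theta c'q$. By \eqref{loc}, the right side is $\Rr^2$ in both cases. Therefore
\begin{equation}\label{O3}
\Omega_3\le C+C_M(\lambda^{-1}+\delta).
\end{equation}

\subsection*{Step 6: estimates for the pressure}
Denote by $\Lambda$ any sum of terms
\[
\cd\,q/\delta,\qquad\cd\,\partial Z,\qquad\ca\,\Sigma/\delta,\qquad\ca\,\partial\Sigma,\qquad\ca\,\Sigma\,\partial Z.
\]
By Step 4, \eqref{R} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Lam}
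\delta^{-1}\|\Lambda\|_{L^1}+\delta^{-1/2}\|\kappa\Lambda\|+\|\Lambda\|_{1/2}+\delta\|\partial\Lambda\|\le\Rr .
\end{equation}
By \eqref{profile}, $E=\delta^{-1}m\Theta'+\tilde E$, where
\[
\tilde E=\delta^{-1}\Theta''(\ell^2-1)+\Theta'\Delta y+\delta\Delta(\chi\sigma)+\delta^{-1}\chi f_1\sigma=\Lambda .
\]

We remove the jump of the pressure by setting $P=\Pi+mF(z)$. The two functions $(\theta f)'E$ and $m\cn(\theta f(\Theta)\nabla y)$ are both of the form $\delta^{-1}m\,\partial_z(\Theta f(\Theta))+\Lambda$. So the terms of size $\delta^{-2}$ cancel, and
\[
-\cn(\theta\nabla P)=\delta^{-1}\Lambda+\{u,v\}+\delta\mu\nabla\theta\cdot\curl\omega-\cn\bigl(\delta\{u,\theta\}\bigr).
\]
By Remark \ref{r:null} and \eqref{struct},
\begin{equation}\label{brackets}
\begin{gathered}
\{u,v\}=\delta^{-1}\cd\,\Tr+\Tr\,\partial(Z,w),\qquad\delta\{u,\theta\}=\ca\,(\Sigma/\delta,\partial Z,\partial w),\\
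\delta\nabla\theta\cdot\curl\omega=\cd\,\partial'\omega+\ca\,\Sigma\,\partial\omega .
\end{gathered}
\end{equation}
Multiply by $J$ and apply Lemma \ref{l:ell} with $s=1/2$. We put $\delta\{u,\theta\}$ in $H$, the term $\cd\,\partial'\omega$ in $G_2$, and all the other terms in $G_1$. Moving a divergence from $H$ to $G$ does not change the normalization of Step 2, because an $L^2$ function with integrable derivative vanishes at $-\infty$. By \eqref{R}, \eqref{T} and \eqref{Lam}, every term is bounded by $\Rr$ in the relevant norm. For instance, $\|\delta^{-1}\cd\,\Tr\|_{L^1}\le C\|\Tr\|_\infty$ and $\|\Sigma\,\partial\omega\|_{L^1}\le C_M\delta\|\partial\omega\|$. With \eqref{trace}, we obtain $P=P_0(t,y)+P_1$ and
\begin{equation}\label{press}
\|\partial_yP_0\|_\infty+\|\partial P_1\|_{1/2}+\|\partial'P\|_\infty\le\Rr .
\end{equation}

\subsection*{Step 7: estimates for the vorticity}
We have $\Pi-\delta E=-m^2(\theta-\theta_-)+\tilde P$, where $\tilde P=P+m^2\chi\sigma-\delta\tilde E$. By \eqref{drift},
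\[
W=m\Theta+2m\theta_-(\ell-1)\one_{y<0}+\delta O(V).
\]
The term $\delta\{\omega,\theta\}$ has the same form as the last line of \eqref{brackets}. Hence \eqref{vort} is of the form \eqref{model}, with
\begin{gather*}
\varrho=1,\quad a_0=m\Theta',\quad a_1=m\Theta,\quad a_2=2m\theta_-,\quad B=\mu\theta g,\\
G=\delta O(V)\,\partial\omega-\tilde E\omega+\cd\,\partial'\omega+\omega\cdot\nabla u-\nabla\theta\times\nabla\tilde P .
\end{gather*}
Take $k=\kappa_-$ and $\varpi=-\mathsf s=e^{-2\gamma z}/\kappa_-^2$. Since $\Theta'>0$, condition \eqref{coer} holds with $c_0=m\theta_-/2$. We claim that
\begin{equation}\label{claim}
|\langle G,\kappa_-^2\omega\rangle|\le\Rr^2+\Rr\Dr_4 .
\end{equation}

The first two terms of $G$ contribute at most $C_M\delta^{1/2}\|V\|_\infty\Dr_4$ and $C_M\|\tilde E\|\,\|V\|_\infty$. Both are acceptable by \eqref{R} and \eqref{Lam}. For each remaining term $G'$, it suffices to check one of the conditions
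\[
{\rm(A)}\quad\|\kappa_-G'\|_{-1/2}\le\Rr,\qquad\qquad{\rm(B)}\quad\delta^{1/2}\|\kappa G'\|\le\Rr .
\]
Here (B) suffices because $\kappa_-^2\le2\kappa e^{-\gamma z}$. The term $\cd\,\partial'\omega$ satisfies (A).

\smallskip\noindent\emph{The stretching term.}
By \eqref{geo} and \eqref{struct},
\[
\omega\cdot\nabla u=\omega'\cdot\partial'u+(\omega\cdot N)\bigl(\delta^{-1}\cd+\ca\,\partial(Z,w)\bigr).
\]
Moreover $\omega\cdot N=N\cdot((\partial',0)\times u)$ is of type $\Tr$. So $\omega'\cdot\partial'u$ satisfies (A), and $\delta^{-1}\cd\,\omega\cdot N$ satisfies (B). For $y>0$, the product $(\omega\cdot N)\,\partial(Z,w)$ satisfies (A), since $\|\Tr\|_\infty\le\Rr$. For $y<0$ it satisfies (B), since $\delta^{1/2}\|V_4\|_\infty\le\Rr$.

\smallskip\noindent\emph{The baroclinic term.}
By Remark \ref{r:null} and \eqref{struct},
\[
\nabla\theta\times\nabla\tilde P=\delta^{-1}\cd\,\partial'P+\delta^{-1}\ca\,\Sigma\,\partial P+\delta^{-2}\ca\,\Sigma+\ca\,\Sigma\,\partial\tilde E+\cd\,\partial'\tilde E .
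\]
The last term satisfies (A) by \eqref{Lam}. The first four satisfy (B). Indeed, up to constants, their norms in (B) are at most
\begin{gather*}
\|\partial'P\|_\infty,\qquad\delta^{-1/2}\bigl(\|\kappa\Sigma\|_\infty\|\partial P_1\|+\|\kappa\Sigma\|\,\|\partial_yP_0\|_\infty\bigr),\\
\Dr_1,\qquad\delta^{1/2}\|\kappa\Sigma\|_\infty\|\partial\tilde E\|,
\end{gather*}
and we use \eqref{R}, \eqref{Lam} and \eqref{press}.

\smallskip
This proves \eqref{claim}. Lemma \ref{l:L2} then yields
\begin{equation}\label{O4}
\Omega_4\le C+C_M(\lambda^{-1}+\delta).
\end{equation}

\subsection*{Step 8: closing the estimates}
Proposition \ref{p:flame}, \eqref{O3} and \eqref{O4} give the bound for $\Omega$. It remains to estimate $\Omega_0$. By \eqref{Sig}, \eqref{q} and \eqref{p}, we have $\|\partial_tZ\|\le\Rr$. The third equation of \eqref{sys} reads
\begin{multline*}
D_tw+\theta\nabla P=-FD_t\nabla y+\delta^{-1}f(\Theta)(m\theta-W)\nabla y\\
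-\delta\mu\theta\curl\omega+\delta\{u,\theta\}.
\end{multline*}
The right side has $\|\cdot\|\le\Rr$, because $\nabla y$ is a function of $(p,q)$ and $K-m=\ca\,(q,\Sigma)$. The same bound holds for $D_tw-\partial_tw$. The horizontal part of $\nabla P_0$ is $-p\,\partial_yP_0/J$, which is square integrable. Therefore
\begin{equation}\label{dt}
\|\partial_tZ\|+\|\partial_tw'\|+\|\partial_tw_3+\theta J^{-1}\partial_yP_0\|\le\Rr .
\end{equation}
Since $\tau$ decreases, integration in time gives $\|Z-Z_0\|+\|w'-w'(0)\|\le C_M\lambda^{-1/2}$. Then \eqref{trace} gives $\|Z-Z_0\|_\infty\le C_M\lambda^{-1/4}$. This proves Proposition \ref{p:apriori}, and with it Theorem \ref{t:unif}.

\section{The thin flame limit}\label{s:lim}
We now prove Theorem \ref{main}. By \eqref{ansatz}, \eqref{w} and \eqref{R},
\begin{equation}\label{shape}
\theta=\Theta(z)+O(\delta^{1/2}),\qquad u=w+m(\Theta(z)-\theta_-)\nabla y+O(\delta^{1/2})
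\end{equation}
uniformly. Also $\theta=\Theta(z)$ for $|z|\le z_1$. So for small $\delta$ the ignition surface is $\{y=0\}$, and $h^\delta=X(\cdot,\cdot,0)$. The functions $w'$ and $w_3-\overline{w_3}$ are uniformly bounded by \eqref{trace}. So is $\overline{w_3}$, by \eqref{mean}. This proves the first assertion.

\subsection{Passage to the limit}
Take $\tau=r/2$. The family $(Z,w)$ is bounded in $L^\infty_tH^1_{\rm loc}(\xR;\Ar^0)$. By \eqref{dt}, its time derivative is bounded in $L^2_tL^2_{\rm loc}(\xR;\Ar^0)$. It is therefore equicontinuous in $(t,y)$. By the theorems of Ascoli and Montel, along a subsequence, $(X,Z,w)$ converges locally uniformly for $t\in[0,T]$, $y\in\xR$ and $|\operatorname{Im}x'|<r/2$. After normalizing its constant, we may also assume that $P$ converges weakly in $L^2_tH^1_{\rm loc}$. We keep the same letters for the limits. They inherit the bounds on $Z$, $w$ and $P$.

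The bounds on $V_1$, $V_2$ and $V_4$ give
\begin{equation}\label{lim0}
\Sigma=0,\qquad q|_{y=0}=0,\qquad\omega=0\ \text{ for }y<0.
\end{equation}
For the second identity, note that $\|\kappa^{-1}q\|_\infty\le C_M\delta^{1/2}$ by \eqref{trace}. By \eqref{shape}, the limits of the temperature, of the velocity and of $\Pi$ are
\[
\theta=\theta_\pm\ \ (\pm y>0),\qquad u=w+m[\theta]\one_{y>0}\,\ell n,\qquad\pi=P-m^2[\theta]\one_{y>0}.
\]
The functions $w$ and $P$ do not jump, and $\ell=1$ at $y=0$. So the last two conditions of \eqref{DL2} hold with $h=X|_{y=0}$.

Away from $y=0$, the field $v$ converges locally uniformly to $u$, and $\nabla v$ is bounded in $L^2$. We can therefore pass to the limit in the third equation of \eqref{sys} and in $\cn v=\delta^{-1}f(\theta)$. This gives \eqref{DL1}. Finally, $W$ tends to $m\theta_+$ for $y>0$ and to $m\theta_-(2\ell-1)$ for $y<0$. With $\mathsf c=\pm m\theta_\pm$ for $\pm y>0$, this means
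\begin{equation}\label{Xlim}
\partial_tX=u\cdot N-|N|(m\theta+\mathsf c\,q).
\end{equation}
The trace of \eqref{Xlim} at $y=0^-$ is the first condition of \eqref{DL2}.

\subsection{Uniqueness of the limit}
It remains to show that the limit does not depend on the subsequence. The reason is that, in our coordinates, the limit system has constant speeds in $y$. Introduce
\[
U=u'+u_3\,p,\qquad\nu=u\cdot N,\qquad B=J\theta g .
\]
The velocity $u$ is a linear function of $(U,\nu)$, with coefficients analytic in $p$. The function $U$ does not jump. By \eqref{geo} and \eqref{mean},
\begin{equation}\label{nu}
\partial_y\nu+\partial'\cdot(Ju')=m[\theta]\,|N|\,\delta_{\{y=0\}},\qquad\overline\nu=0\ \text{ for }y<0.
\end{equation}

In this subsection, $\Tr$ denotes any function which, on each side of $y=0$, is a sum of terms $a(p,q,u)\,\partial'(p,q,u)$, with $a$ analytic in $(p,q)$ and polynomial in $u$. By \eqref{Xlim} and \eqref{nu}, the functions $\partial_tp$, $\partial_yp$, $\partial_y\nu$ and $(\partial_t+\mathsf c\,\partial_y)q$ are of type $\Tr$ on each side. For $y<0$ so is $\partial_yu$, since $\cn u=0$ and $\curl u=0$ there. So \eqref{DL1} reads $(\partial_t+\mathsf c\,\partial_y)u+\theta\nabla P=\Tr$, and for $y<0$ we may replace $\mathsf c$ by any constant. Using \eqref{lim0}, we obtain, on the whole of $\xD$,
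\begin{equation}\label{limsys}
\left\{\begin{aligned}
&\partial_tp=\Tr,&&(\partial_t\pm m\theta_\pm\partial_y)(\one_{\pm y>0}\,q)=\Tr,\\
&\partial_t\nu+B^{3\beta}\partial_\beta P=\Tr,\quad&&(\partial_t+m\theta_+\partial_y)U+\theta\,\partial'P=\Tr .
\end{aligned}\right.
\end{equation}
Likewise, for $i=1,2$,
\[
\partial_t(Ju_i)+\partial_y(\mathsf cJu_i)+B^{i\beta}\partial_\beta P=\Tr+[\mathsf cJu_i]\,\delta_{\{y=0\}}.
\]
Differentiating \eqref{nu} in time now shows that $P$ solves \eqref{ellip}, including the condition on the mean flux, with
\begin{equation}\label{limP}
H^\alpha=\Tr,\qquad G=\bigl(\Tr|_{y=0^+}+\Tr|_{y=0^-}\bigr)\delta_{\{y=0\}} .
\end{equation}

Consider two such limits, and denote differences by a dot. Take $\tau=r/4-\lambda_1t$, and set
\[
\mathbf e_s=\|(\dot p,\dot q,\dot U)\|_{s+1}+\|\partial_y(\dot q,\dot U)\|_s+\|\partial'\dot\nu\|_s .
\]

\begin{lemma}\label{l:stab}
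If $\lambda_1$ is large and $T_1=\min(T,r/(8\lambda_1))$, then $\int_0^{T_1}\mathbf e_{1/2}^2\,dt\le C\mathbf e_0(0)^2$.
\end{lemma}
\begin{proof}
Since $\tau\le r/4$, the bounds on the two solutions hold in every $\Ar^s$, uniformly in time. By \eqref{limP} and Lemma \ref{l:ell}, their pressures satisfy \eqref{press} with a constant on the right.

We have $\partial_y\dot p=\partial'\dot J$, so the trace of $\dot p$ is bounded by $C\mathbf e_{1/2}$. By \eqref{nu}, so is the mean of $\dot\nu$. Hence $\dot u$ is bounded by $C\mathbf e_{1/2}$ in $(L^2+L^\infty)(\xR;\Ar^{3/2})$, and $\|\dot\Tr\|_{1/2}\le C\mathbf e_{1/2}$. This applies in particular to $\partial_y\dot\nu$, and therefore controls $\partial_y\dot u$, on each side. With derivatives taken on each side, the product rule and \eqref{trace} now give
\[
\|\dot\Tr\|_{1/2}+\|\partial_y\dot\Tr\|_{-1/2}+\|\dot\Tr\|_\infty\le C\mathbf e_{1/2}.
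\]
Apply Lemma \ref{l:ell} to $\dot P$, with $H=\dot\Tr-\dot B\,\partial P$. This yields
\[
\|\partial_y\dot P_0\|_\infty+\|\partial\dot P_1\|_{1/2}+\|\partial'\dot P\|_\infty\le C\mathbf e_{1/2}.
\]

Split $\dot q$ into its two halves and differentiate \eqref{limsys}. Each function $\phi$ whose norm $\|\phi\|_s$ enters $\mathbf e_s$ then solves
\[
(\partial_t+a\,\partial_y)\phi=G_1+G_2\,\delta_{\{y=0\}},\qquad\|G_1\|_{-1/2}+|G_2|_0\le C\mathbf e_{1/2}.
\]
Here $a$ is a constant, and $a\neq0$ whenever $G_2\neq0$. The analytic weight adds the damping $\lambda_1(1+|\xi|)$ to each Fourier mode. Integration along the characteristics gives
\[
\lambda_1\int\|\phi\|_{1/2}^2\le C\|\phi(0)\|^2+C\int\bigl(\lambda_1^{-1}\|G_1\|_{-1/2}^2+|G_2|_0^2\bigr).
\]
We sum over $\phi$ and take $\lambda_1$ large.
\end{proof}

Any two limits have the same initial data, so $p$, $q$ and $u$ agree on $[0,T_1]$. By \eqref{Xlim}, so does $X$. Repeating the argument covers $[0,T]$. Thus the whole family converges, and Theorem \ref{main} is proved.

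\section{The Darrieus--Landau instability}\label{s:inst}
The estimates of \cite{Al} hold in Sobolev spaces. For thin flames, the next result excludes any bound $\|\partial'h^\delta(t)\|_{L^2}\le C\|h_0\|_{H^s}$ which is uniform in $\delta$, however large $s$ is and however small the data are.

Fix $\chi_0\in C_0^\infty(\xR)$ equal to $1$ near $0$. For an integer $j\ge1$ and small $\eps>0$, consider the data
\[
h_0=\eps\cos(jx_1),\qquad X_0=y+\chi_0(y)(h_0+y\nu_0),\qquad u_\star=0,
\]
where $\nu_0=(1+|\partial'h_0|^2)^{1/2}-1$.

\begin{proposition}
There are $T_1>0$ and $c_*>0$ such that, for all $j\ge1$ and $t\in[0,T_1]$,
\[
\liminf_{\eps\to0}\ \lim_{\delta\to0}\ \eps^{-1}\|\partial'h^\delta(t)\|_{L^2(\xT^2)}\ge c_*e^{c_*jt}.
\]
\end{proposition}
\begin{proof}
For fixed $j$, the function $X_0-y$ and its derivatives tend to $0$ with $\eps$ on the strip of width $1$. So, for $\eps$ small in terms of $j$, all the constants above can be chosen independently of $j$ and $\eps$. This includes $T_1$.

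Compare the limit solution with the planar one by Lemma \ref{l:stab}. The difference is $O(\eps)$ in the norms of that lemma. By \eqref{limsys}, so are $\partial_t\dot p$ and $\partial_t\partial'\dot\nu$ in $L^2$. Divide the difference by $\eps$ and take a weak limit $(\tilde h,\tilde u,\tilde P)$. On each side of $y=0$ it satisfies
\[
(\partial_t+m\theta_\pm\partial_y)\tilde u+\theta_\pm\partial\tilde P=0,\qquad\partial\cdot\tilde u=0.
\]
At $y=0^\pm$ it satisfies $\tilde u_3=\partial_t\tilde h$, $[\tilde u']=-m[\theta]\partial'\tilde h$ and $[\tilde P]=0$. The field $\tilde u$ is irrotational for $y<0$, and initially on both sides.

Take the coefficients of $\cos(jx_1)$, and call $a(t)$ that of $\tilde h$. The pressure is harmonic, so its coefficient is $\mathsf p(t)e^{-j|y|}$. The coefficient of $\partial_y\tilde u_3$ is $ja'$ at $y=0^-$, and $ja'-m[\theta]j^2a$ at $y=0^+$. The equations for $\tilde u_3$ at $y=0^\mp$ are therefore
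\[
\theta_-^{-1}a''+mja'+j\mathsf p=0,\qquad\theta_+^{-1}a''+mja'-m^2[\theta]j^2a-j\mathsf p=0 .
\]
Their sum is Landau's equation
\[
(\theta_-^{-1}+\theta_+^{-1})\,a''+2mj\,a'-m^2[\theta]j^2a=0 .
\]
Initially $a=1$. The flow is then irrotational for $y>0$ too, so $-ja'(0)=ja'(0)-m[\theta]j^2$. Hence $a(t)=a_1(jt)$, where $a_1$ does not depend on $j$ and $a_1'(0)=m[\theta]/2>0$. The characteristic roots have opposite signs, so $a_1$ is increasing and grows exponentially.
\end{proof}

\appendix
\section{Computation of the equations}
We prove Lemma \ref{l:alg}.

\subsection{The temperature}
By \eqref{P} and the equation for $\sigma$,
\[
\delta\theta^{-1}\Pp\theta=K(\Theta'+\chi'\sigma)-\ell^2(\Theta''+\chi''\sigma)-2\delta\chi'\nabla y\cdot\nabla\sigma+\chi(f_1\sigma+S).
\]
We have $\chi S=S$ and $\Theta'K_0+S=m\Theta'+\Theta''(\ell^2-1)$. By the definition of $K$, the right side equals $m\Theta'-\Theta''+\chi f_1\sigma=f(\theta)$. Thus $D_t\theta=\theta E$.

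\subsection{The velocity}
Let $R=\cn v-\delta^{-1}f(\theta)$. Then $\cn u=E+R$ and $\delta\Delta v-\nabla f(\theta)=\delta(\nabla R-\curl\omega)$. Take the divergence of the third equation of \eqref{sys}, and use the fourth together with
\[
\cn D_tv=D_t\cn v+\cn u\,\cn v+\{u,v\}.
\]
The result is
\[
D_tR+\bigl(\cn u+\delta^{-1}f(\theta)\bigr)R=\delta\mu\cn(\theta\nabla R).
\]
Since $R(0)=0$ and $\cn u\in L^2_tL^\infty_x$, the $L^2$ estimate gives $R=0$.

Next, $D_t\theta=\theta\cn u$ implies $D_t\nabla\theta=\theta\nabla E-\{u,\theta\}$. Hence
\[
D_tu+\theta\nabla(\Pi-\delta E)=-\delta\mu\theta\curl\omega .
\]
This is the momentum equation, because $\Delta u=\nabla E-\curl\omega$. Its curl is \eqref{vort}, because $-\curl(\theta\curl\omega)=\cn(\theta\nabla\omega)-\{\omega,\theta\}$.

\subsection{The equation for $\ell$}
Apply $n\cdot\nabla=n'\cdot\partial'+\ell\partial_y$ to the identity $D_ty=W$. This gives
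\[
D_t\ell=n\cdot\nabla W-\ell\cn u+\ell\bigl(\partial'\cdot u'-n\cdot(n'\cdot\partial'u)\bigr).
\]
We have $\theta\cn u=W\partial_y\theta+\chi D_t'\sigma$ and $W=\theta(K+\delta\Delta y)$. So the terms containing $\partial_y\theta$ cancel:
\[
n\cdot\nabla W-\ell\cn u=\theta\,n\cdot\nabla(K+\delta\Delta y)+(K+\delta\Delta y)\,n'\cdot\partial'\theta-\ell\theta^{-1}\chi D_t'\sigma .
\]
Finally, $\nabla y=\ell n$ and $|n|=1$ give $n\cdot\nabla\Delta y=\Delta\ell-\ell|\nabla n|^2$. This proves \eqref{ell}.

\end{document}
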